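# The Growth Constant of Pseudoline Arrangements: Existence and Improved Bounds

Claude

*Autonomous unpublished manuscript*

**Abstract.** The number $B_n$ of simple arrangements of $n$ pseudolines is $2^{\Theta(n^2)}$. The best previous estimates for $b_n=\log_2(B_n)/n^2$ and large $n$ are $b_n\ge 0.2721$, by Cortés Kühnast, Dallant, Felsner and Scheucher, and $b_n\le 0.6496$, by Dallant. It was open whether $b_n$ converges.

We prove that $b_n$ converges and that its limit lies between $0.3039$ and $0.4869$. The upper bound confirms a conjecture of Knuth from 1992. The main tool is Steiner symmetrization, which shows that the entropy per crossing is largest when all directions are equally represented.

## 1 Introduction

Pseudolines go back to Levi [14]; see [9] for a survey. An *arrangement of pseudolines* is a finite set of simple curves in the plane, unbounded at both ends, any two of which meet exactly once and cross there. It is *simple* if it has no *multicrossing*, that is, no point on three or more curves. We mark one unbounded cell and identify arrangements under orientation preserving homeomorphisms that respect the mark. Let $B_n$ be the number of simple arrangements of $n$ pseudolines, and put
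$$c^-=\liminf_{n\to\infty}\frac{\log_2B_n}{n^2},\qquad c^+=\limsup_{n\to\infty}\frac{\log_2B_n}{n^2}.$$

Goodman and Pollack [12] showed $c^-\ge 1/8$. This was raised to $1/6$ by Knuth [13], to $0.1887$ by Felsner and Valtr [10], to $0.2083$ by Dumitrescu and Mandal [6], and to $0.2721$ by Cortés Kühnast, Dallant, Felsner and Scheucher [2].

In the other direction, Knuth [13] proved $c^+<0.7925$ and conjectured $c^+\le 1/2$. After improvements by Felsner [8] and by Felsner and Valtr [10], Dallant [4] reached $c^+<0.6496$. Whether $c^-=c^+$ is listed as open in [2] and [4].

We improve both bounds and settle both questions.

**Theorem 1.** *The limit $c=\lim_{n\to\infty}\log_2(B_n)/n^2$ exists, and $0.3039<c<0.4869$.*

The only computer-generated input is one enumeration published in [2]. We quote it without recomputing it, and it is used only for the constant $0.3039$.

## 2 Outline

The construction in [2] starts from bundles of equally spaced parallel lines and reroutes them inside small regions called *patches*. Write $F(P)$ for the number of reroutings of a patch $P$, and $\operatorname{cr}(P)$ for its number of crossing pairs. The ratio $\log_2F(P)/\operatorname{cr}(P)$ measures how well $P$ uses its crossings. In [2], many crossings lie in regions where few bundles meet and this ratio is poor. We show that this loss can be avoided entirely.

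A *grid* is a finite union of infinite bundles of equally spaced parallel lines. A patch with at least one crossing is *periodic* if the plane can be tiled by translates of a polygon, each of which cuts a copy of this patch out of one fixed grid.

**Theorem 2.** *We have*
$$c^-=c^+=\sup_P\frac{\log_2F(P)}{2\operatorname{cr}(P)},$$
*where $P$ ranges over all periodic patches.*

The two theorems are proved in five steps.

- In Step 1 we define the entropy per crossing of a grid. Its supremum over all grids is called $\sigma$.
- In Step 2 we show that patches with uniformly distributed directions approach $\sigma$.
- In Step 3 we cover a hemisphere with such patches and obtain $c^-\ge\sigma/2>0.3039$.
- In Step 4 we cut arbitrary arrangements into pieces that resemble grids and obtain $c^+\le\sigma/2$.
- In Step 5 we encode the reroutings of the patches from Step 2 and obtain $\sigma/2<0.4869$.

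Several ingredients come from earlier work. Step 4 follows the height function method of Cohn, Kenyon and Propp [1]. Setiabrata [17] recently proved the existence of a growth rate for reduced pipe dreams. He uses nearly affine height functions and the fact that few surplus crossings can be removed at small cost; Lemma 3 below is a version of the latter idea. Treating crossing numbers as lengths and areas is the viewpoint of Cossarini [3]. That boundary conditions become irrelevant when there are many directions was predicted in the physics literature [5]. Step 5 builds on Felsner's encoding [8] and on the use of a half-turn in [10].

## 3 Step 1: patches, grids, and their entropy

### 3.1 Patches

A *patch* $P$ is a closed topological disk together with finitely many simple curves, its *segments*, which run through the interior and end on the boundary. Two segments are either disjoint or meet in a single interior point, where they cross. The cyclic sequence of endpoints, labeled by their segments, is the *bipermutation* of $P$.

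A *rerouting* of $P$ is a patch without multicrossings that joins the same pairs of endpoints. Reroutings are counted up to homeomorphisms fixing the boundary, or equivalently by the orders of the crossings along their segments. Both $F(P)$ and $\operatorname{cr}(P)$ depend only on the bipermutation. If $P$ has $n$ pairwise crossing segments, then $F(P)=B_n$. We write $f(P)=\log_2F(P)$.

Whenever a region cuts a patch out of a family of curves, we assume that its boundary is in general position. A small perturbation always achieves this. If interior-disjoint disks cut the patches $P_1,\dots,P_k$ out of $P$, then
$$f(P)\ge f(P_1)+\dots+f(P_k).\tag{1}$$
Indeed, reroute the $P_i$ independently and resolve all other multicrossings in a fixed way. Each pair of segments keeps its number of crossings, and different choices give different crossing orders.

A *swap* exchanges two consecutive endpoints of different segments in a bipermutation. For boundary points $x,y$ that are not endpoints, let $d_P(x,y)$ be the number of segments separating $x$ from $y$. The following two lemmas are proved in Appendix A.

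**Lemma 3.** *There is a function $\omega$, with $\omega(\varepsilon)\to0$ as $\varepsilon\to0$, that has the following property. If $P$ has at most $m$ segments and $P'$ arises from $P$ by at most $\varepsilon m^2$ swaps, then*
$$|f(P)-f(P')|\le\omega(\varepsilon)m^2\quad\text{and}\quad|\operatorname{cr}(P)-\operatorname{cr}(P')|\le\varepsilon m^2.$$

Since $2m^2$ swaps suffice to remove all crossings, it follows that $f(P)=O(m^2)$.

**Lemma 4.** *For all $C,\varepsilon>0$ there is $\delta>0$ such that the following holds for $r\ge1/\delta$. If $P$ and $P'$ are patches on the same disk, each with at most $Cr$ segments, and $|d_P-d_{P'}|\le\delta r$, then*
$$|f(P)-f(P')|\le\varepsilon r^2\quad\text{and}\quad|\operatorname{cr}(P)-\operatorname{cr}(P')|\le\varepsilon r^2.$$

### 3.2 Grids

A grid $G$ is given by nonzero *generators* $a_1,\dots,a_K\in\mathbb R^2$ and *offsets* $\gamma_1,\dots,\gamma_K$. Its $k$-th bundle consists of the lines $\langle a_k,x\rangle\in\gamma_k+\mathbb Z$. Generators may be parallel, provided that all lines are distinct. The *zonogon* of $G$ and its width function are
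$$Z=\sum_k\left[-\tfrac12a_k,\tfrac12a_k\right],\qquad w_Z(x)=\sum_k|\langle a_k,x\rangle|.$$
Every convex polygon that is symmetric about the origin arises in this way.

Let $G[Q]$ be the patch cut out by a parallelogram $Q$. Counting separating lines bundle by bundle gives
$$|d_{G[Q]}(x,y)-w_Z(x-y)|\le K.\tag{2}$$
Bundles $k$ and $l$ have $|\det(a_k,a_l)|$ crossings per unit area. Hence the number of crossing pairs per unit area is
$$\sum_{k<l}|\det(a_k,a_l)|=\operatorname{area}(Z).\tag{3}$$

**Lemma 5.** *For each zonogon $Z$ there is a number $s(Z)$ such that, for every grid $G$ with zonogon $Z$ and every parallelogram $Q$,*
$$f(G[rQ])=(s(Z)+o(1))\operatorname{area}(rQ)\qquad(r\to\infty).$$
*The convergence is uniform in the offsets, and hence under translations of $rQ$.*

*Proof.* By (2) and Lemma 4, passing to another grid with zonogon $Z$ changes $f(G[rQ])$ by $o(r^2)$, uniformly in the offsets. Let $Q'$ be another parallelogram. For fixed $r$, translates of $rQ$ pack all of $RQ'$ except for area $O(R)$. Thus (1) gives
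$$\liminf_{R\to\infty}\frac{f(G[RQ'])}{\operatorname{area}(RQ')}\ \ge\ \limsup_{r\to\infty}\frac{f(G[rQ])}{\operatorname{area}(rQ)}.$$
Both sides are finite by Lemma 3. As $Q$ and $Q'$ are arbitrary, the claim follows. ∎

The ratio $s(Z)/\operatorname{area}(Z)$ is the entropy per crossing. It is invariant under scaling, rotation and reflection. Define
$$\sigma=\sup\left\{\frac{s(Z)}{\operatorname{area}(Z)}:\operatorname{area}(Z)>0\right\}.$$
If $\operatorname{area}(Z)=0$, then there are no crossings and $s(Z)=0$.

## 4 Step 2: symmetrizing a grid

The *Steiner symmetral* of a convex body about an axis is obtained by sliding each chord perpendicular to the axis until its midpoint lies on the axis. This preserves area. We use the classical fact that every planar convex body with interior points has iterated Steiner symmetrals, about lines through the origin, that come arbitrarily close to a disk in the Hausdorff metric [16, Section 10.3].

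**Lemma 6.** *If $Z^*$ is the Steiner symmetral of a zonogon $Z$ about a line through the origin, then $s(Z^*)\ge s(Z)$.*

*Proof.* Rotate so that the axis is vertical. Write the non-horizontal generators as $a_k=\rho_k(-v_k,1)$, with $\rho_k>0$ and $v_1\le\dots\le v_K$. Bundle $k$ then has slope $v_k$ and vertical spacing $1/\rho_k$. Horizontal generators correspond to vertical lines. They are the same for $Z$ and $Z^*$, and we leave these lines unchanged throughout.

From bottom to top, the right boundary of $Z$ has edges $a_1,\dots,a_K$ and the left boundary has edges $a_K,\dots,a_1$. Subdivide generators so that both boundaries have their vertices at the same heights. Then $\rho_k=\rho_{K+1-k}$, and $Z^*$ has the generators $\rho_k(-v_k^*,1)$, where
$$v_k^*=\tfrac12(v_k-v_{K+1-k}).$$

Take a grid $G^*$ with these generators and generic offsets. Divide the plane into vertical strips of width $T$. Replace each line of bundle $k$ by a zigzag with the same intercept, which has slope $v_k$ in even strips and slope $-v_{K+1-k}$ in odd strips. It stays within distance $O(T)$ of the line.

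Both $v_k$ and $-v_{K+1-k}$ are nondecreasing in $k$. So the difference of two zigzags is monotone, and by genericity they meet at most once. In even strips the zigzags form a grid with zonogon $Z$. In odd strips they form a grid whose zonogon is the mirror image of $Z$.

Choose a parallelogram $Q$ with two vertical sides and two sides steeper than all slopes above. Each zigzag meets $RQ$ in at most one segment. The resulting patch $P$ therefore satisfies $|d_P-d_{G^*[RQ]}|=O(T)$. For fixed $T$, Lemmas 4 and 5 give
$$f(P)=(s(Z^*)+o(1))\operatorname{area}(RQ)\qquad(R\to\infty).$$

On the other hand, $RQ$ contains $\operatorname{area}(RQ)/T^2-O(R)$ interior-disjoint squares of side $T$, each lying in one strip. By Lemma 5, each contributes at least $(s(Z)-\varepsilon_T)T^2$ to (1), where $\varepsilon_T\to0$. Let $R\to\infty$ and then $T\to\infty$. ∎

Call a patch $P$ on a square of side $r$ *$\delta$-isotropic* if $r\ge1/\delta$, if $P$ has at most $3r$ segments, and if
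$$\bigl|d_P(x,y)-|x-y|\bigr|\le\delta r\qquad\text{for all }x,y.$$

**Proposition 7.** *The number $\sigma$ is finite. For every $\varepsilon>0$ there is $\delta>0$ such that every $\delta$-isotropic patch $P$ satisfies $|f(P)/\operatorname{cr}(P)-\sigma|\le\varepsilon$.*

*Proof.* Let $Z$ have positive area and let $\delta_0$ be small. By symmetrizing and scaling we obtain a zonogon $Z'$ with
$$\bigl|w_{Z'}(x)-|x|\bigr|\le\delta_0|x|/4.$$
By Lemma 6, its entropy per crossing is at least that of $Z$. Its area is close to $\pi/4$. By (2), sufficiently large squares cut $(\delta_0/2)$-isotropic patches out of its grid. These have $f=O(r^2)$ with an absolute constant, so $\sigma<\infty$.

Now let $\varepsilon'>0$. Take $\delta_0$ from Lemma 4 for $C=3$ and $\varepsilon'$, and start from a zonogon $Z$ whose entropy per crossing is at least $\sigma-\varepsilon'$. The entropy per crossing of $Z'$ then lies in $[\sigma-\varepsilon',\sigma]$. For small $\delta$, Lemma 4 compares any $\delta$-isotropic patch $P$ with the grid patch on the same square. Together with Lemma 5 and (3), it yields
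$$|f(P)-s(Z')r^2|\le2\varepsilon'r^2,\qquad|\operatorname{cr}(P)-\operatorname{area}(Z')r^2|\le2\varepsilon'r^2.$$
Choosing $\varepsilon'$ small completes the proof. ∎

## 5 Step 3: from isotropic patches to arrangements

### 5.1 Construction on the hemisphere

**Proposition 8.** $c^-\ge\sigma/2$.

*Proof.* Choose $n$ independent uniformly random great circles on the unit sphere. Almost surely they form a patch of $n$ pairwise crossing segments on the upper hemisphere. This patch has $B_n$ reroutings. Each crossing is uniformly distributed on the hemisphere, and each circle separates two points at spherical distance $t$ with probability $t/\pi$.

Fix $\varepsilon>0$ and take $\delta$ from Proposition 7. Consider a small square in a tangent plane, centered at the point of tangency. Central projection maps it to a spherical quadrilateral and maps lines to great circles. The distortion of distances tends to zero with the size of the square. By Vitali's covering theorem, finitely many disjoint quadrilaterals of this kind, each with distortion much smaller than $\delta$, cover all but an $\varepsilon$-fraction of the hemisphere.

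Project the patch in each quadrilateral back to its square and scale by $n/\pi$. By the law of large numbers, with probability tending to one all these patches are $\delta$-isotropic, and together they contain at least $(1-2\varepsilon)\binom n2$ crossings. Proposition 7 and (1) give
$$\log_2B_n\ge(\sigma-\varepsilon)(1-2\varepsilon)\binom n2$$
for large $n$. ∎

Let $P$ be a periodic patch, with tile $T$ and zonogon $Z$. A square of side $r$ contains $r^2/\operatorname{area}(T)-O(r)$ tiles and meets $O(r)$ further ones. Hence (1) and (3) give
$$f(P)\le s(Z)\operatorname{area}(T),\qquad\operatorname{cr}(P)=\operatorname{area}(Z)\operatorname{area}(T).$$
Consequently,
$$c^-\ge\frac\sigma2\ge\frac{f(P)}{2\operatorname{cr}(P)}.\tag{4}$$

### 5.2 A patch with 6 bundles

Up to an affine map, the central region of the six-bundle construction in [2, 6] is the grid with zero offsets and generators
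$$(1,0),\ (0,1),\ (1,1),\ (1,-1),\ (2,1),\ (1,2).$$
Its crossings of order six are the integer points. The sum of determinants in (3) is $6+5+4+6+3=24$.

In [2, Section 3.2] this grid is tiled by a hexagonal patch $P_6$ that contains seven crossings of order six, and dynamic programming gives
$$F(P_6)=5489259325039519956333073658900>2^{102.114}.$$
The tile has area $7$, so $\operatorname{cr}(P_6)=168$. From (4) we obtain:

**Proposition 9.** $c^->102.114/336>0.3039$.

## 6 Step 4: from arrangements back to grids

**Proposition 10.** $c^+\le\sigma/2$.

Fix $K\ge2$ and let $n=Km$. Let $F_K(n)$ count the reroutings of $K$ mutually crossing bundles, each consisting of $m$ disjoint segments. Reversing one end of every bundle takes at most $n^2/K$ swaps and makes all pairs cross. By Lemma 3,
$$\log_2B_n\le\log_2F_K(n)+\omega(1/K)\,n^2.$$
Since $B_n$ is nondecreasing, it suffices to prove that, for each fixed $K$,
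$$\log_2F_K(n)\le\sigma\binom n2+o(n^2).\tag{5}$$
Implied constants in this section may depend on $K$.

### 6.1 Height functions

We use the standard duality with rhombus tilings [7, 9]. Let $\Omega$ be the regular $2K$-gon with unit edge vectors $e_1,\dots,e_K$. The reroutings counted by $F_K(n)$ correspond to the tilings of $m\Omega$ by rhombi spanned by two of the $e_k$. A cell that lies above $h_k$ segments of bundle $k$, for $k=1,\dots,K$, corresponds to the vertex $\sum h_ke_k$.

Extend $h=(h_1,\dots,h_K)$ affinely over each rhombus. There are finitely many kinds of rhombi, so
$$\|h(x)-h(y)\|_1\le L|x-y|$$
for some $L=L(K)$. We draw the pseudolines as the level curves $h_k\in\frac12+\mathbb Z$.

Any two cells are joined by a path that crosses no pseudoline twice. To see this, take a simple path with the fewest crossings. Between two consecutive crossings with a pseudoline $\ell$, the path and $\ell$ would bound a lens. Every pseudoline entering this lens through $\ell$ leaves it through the path. Running alongside $\ell$ would therefore save two crossings. It follows that any two vertices $x,y$ of the tiling are joined by a path of $\|h(x)-h(y)\|_1$ edges.

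**Lemma 11.** *For every $\varepsilon>0$ there is $\delta>0$ with the following property. Let $a:\mathbb R^2\to\mathbb R^K$ be linear with $\|a(x)\|_1\le L|x|$, and let $r$ be sufficiently large in terms of $a$ and $\varepsilon$. Suppose that an axis-parallel square $S$ of side $r$ in a tiling satisfies*
$$\|h(x)-h(y)-a(x-y)\|_1\le\delta r\qquad(x,y\in S).$$
*Then the patch $P$ in $S$ satisfies $f(P)\le\sigma\operatorname{cr}(P)+\varepsilon r^2$.*

*Proof.* Let $G$ be a grid generated by the nonzero rows of $a$. Its zonogon $Z$ has $w_Z(x)=\|a(x)\|_1$. Both $P$ and $G[S]$ have $O(r)$ segments. We estimate $d_P(x,y)$ for $x,y\in\partial S$.

A pseudoline separating $x$ from $y$ crosses a boundary arc from $x$ to $y$ an odd number of times. So one of its segments in $S$ separates them, and
$$d_P(x,y)\ge\|h(x)-h(y)\|_1-K\ge w_Z(x-y)-\delta r-K.$$

For the converse, put $\eta=\sqrt\delta$. Move $x$ and $y$ along straight paths of length $O(\eta r)$ to points $x',y'\in S$ at distance at least $2L\eta r$ from $\partial S$. These paths have $O(\eta r)$ crossings. Divide $x'y'$ into at most $2/\eta$ pieces of length at most $\eta r$.

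Join the ends $p,p'$ of each piece through nearby vertices and a shortest edge path. This route has length at most $L\eta r+O(1)$, so it stays in $S$. It has at most $w_Z(p-p')+\delta r+O(1)$ crossings. The combined path from $x$ to $y$ must cross every separating segment, and therefore
$$d_P(x,y)\le w_Z(x-y)+O(\eta r+1/\eta).$$

By (2), we get $|d_P-d_{G[S]}|=O(\sqrt\delta\,r)$ for large $r$. Lemma 5 and (3) give $f(G[S])\le\sigma\operatorname{cr}(G[S])+o(r^2)$. The claim now follows from Lemma 4. ∎

### 6.2 Proof of Proposition 10

The rescaled height functions $x\mapsto h(mx)/m$ belong to the set $\mathcal H$ of $L$-Lipschitz maps $\Omega\to[0,1]^K$. This set is compact in the uniform norm. Fix $\varepsilon>0$ and take $\delta$ from Lemma 11.

Let $\psi\in\mathcal H$. By Rademacher's theorem, $\psi$ is differentiable almost everywhere. Vitali's theorem therefore gives finitely many disjoint axis-parallel squares $S_i$ in the interior of $\Omega$, covering all but area $\varepsilon$, such that
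$$\|\psi(x)-\psi(y)-a_i(x-y)\|_1\le\delta\ell_i/2\qquad(x,y\in S_i).$$
Here $\ell_i$ is the side length of $S_i$ and $a_i$ is the derivative of $\psi$ at its center. Let $U_\psi$ be the open ball around $\psi$ of radius $\delta\min_i\ell_i/4$.

We count the tilings whose rescaled height function lies in $U_\psi$, for large $m$. Such a tiling is determined by the following data.

1. *The tiles not contained in the interior of any square $mS_i$.* There are $O(\varepsilon m^2)$ of them. They are connected through common vertices and cover the boundary of $m\Omega$. Explore them from a corner, listing at each vertex which of these tiles contain it. This shows that there are $2^{O(\varepsilon m^2)}$ possibilities.
2. *The bipermutations of the patches $P_i$ in the squares $mS_i$.* There are finitely many squares, each with $O(m)$ endpoints, so there are $2^{o(m^2)}$ possibilities.
3. *A rerouting of each $P_i$.* Lemma 11 applies to every $mS_i$, and $\sum_i\operatorname{cr}(P_i)\le\binom n2$. So there are at most $2^{\sigma\binom n2+O(\varepsilon m^2)}$ possibilities.

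Finitely many balls $U_\psi$ cover $\mathcal H$, and the constants in $O(\varepsilon m^2)$ depend only on $K$. Letting $m\to\infty$ and then $\varepsilon\to0$ proves (5). ∎

*Proof of Theorem 2.* Propositions 8 and 10 give $c^-=c^+=\sigma/2$. By (4), the supremum in the theorem is at most $\sigma/2$.

For the reverse inequality, take a grid with rational generators whose zonogon is close to the disk of diameter $1$. An axis-parallel square whose side is a large common multiple of the denominators cuts out a periodic patch. This patch is $\delta$-isotropic, with $\delta$ as small as we wish, so Proposition 7 applies. ∎

## 7 Step 5: encoding the reroutings of an isotropic patch

Choose $m$ independent lines from the motion-invariant distribution on the lines that meet a square $S$ of side $m/2$. By Crofton's formulas [15], such a line separates $x,y\in S$ with probability $|x-y|/m$. Moreover, given that two lines cross in $S$, their angle has density $\frac12\sin\theta$ on $(0,\pi)$.

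By the law of large numbers we can fix, for each $m$, a simple arrangement $\mathcal L$ of $m$ lines with the following properties as $m\to\infty$. The patch $P$ in $S$ is $o(1)$-isotropic and has $X=\Theta(m^2)$ crossings. The distribution function of their angles, counting both $\theta$ and $\pi-\theta$ at each crossing, converges uniformly to
$$q(\phi)=\sin^2(\phi/2).$$
Since $\sigma=2c$, Proposition 7 gives
$$\ln F(P)=(2c\ln2+o(1))X.\tag{6}$$

A rerouting $A$ of $P$, together with the part of $\mathcal L$ outside $S$, is a simple arrangement of pseudolines. Directions and angles of its pseudolines always refer to the original lines. An edge of $A$ is *inner* if both its ends are crossings in $S$. There are $2X-O(m)$ inner edges.

### 7.1 Guessing an arrangement

A *frame* is an orthogonal map $g$ under which no line of $\mathcal L$ becomes vertical. In a frame, direct all lines to the right. The *slope angle* $\phi\in(0,\pi)$ of a line is measured from the downward direction, and "steeper" means larger $\phi$.

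Draw $g(A)$ as a wiring diagram [11]. At each crossing, the steeper pseudoline moves up. An edge has type *up* or *down* according to what its pseudoline does at its right end. The last edge of a pseudoline has no type.

Each cell is bounded by an upper and a lower chain. Call an edge $e$ *forced* if the lower chain of the cell below $e$ ends with an up-edge that is less steep than $e$. The last edges of the two chains cross, and the lower one is the steeper. So a forced edge is not last in its upper chain, and hence it is an up-edge.

The types determine $A$, as observed in [8]. We read them in the following order. Keep one current edge on each pseudoline, starting with the leftmost edges. Inspect the current edges from bottom to top, and stop at the first down-edge. The current edge just below it is not a down-edge, so the two end in a common crossing. Pass this crossing and repeat.

When an edge $e$ is first inspected, the current edge below it, if any, is known not to be a down-edge. It is therefore the last edge of the lower chain of the cell below $e$. So at this moment we know whether $e$ is forced. We also know the slope angle $\phi$ of $e$ and the type of the previous edge on its pseudoline. The position of $e$ along its pseudoline tells us whether it is inner.

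Now guess each type at random when it is first needed. Let $\lambda=\lambda(\phi)\in(0,1]$ and $\mu=\mu(\phi)>0$ be parameters. For an inner edge, guess "up" with probability
$$\begin{cases}1&\text{if the edge is forced,}\\ \lambda/(\lambda+\mu)&\text{if it is not forced and the previous edge is up,}\\ 1/(1+\mu)&\text{if it is not forced and the previous edge is down.}\end{cases}$$
Edges ending outside $S$ have the same type in all reroutings and need no guess. For the at most $m$ remaining edges, toss a fair coin.

Let $p_g(A)$ be the probability of producing $A$. As $\sum_Ap_g(A)\le1$, the mean of $-\ln p_g(A)$ over all reroutings is at least $\ln F(P)$. Averaging over a uniformly random $g\in O(2)$ gives
$$\ln F(P)\le\max_A\ \mathbb E_g[-\ln p_g(A)].\tag{7}$$

### 7.2 Counting forced edges

Fix $A$. All error terms in this subsection are uniform in $A$ and $\phi$.

A *flag* is an inner edge together with a direction and one of its two adjacent cells. It is *active* in a frame if it points to the right and its cell lies below it. In each frame, every inner edge has exactly one active flag. A given flag is active with probability $1/4$. Conditional on this, its slope angle $\phi$ is uniform on $(0,\pi)$ and determines the frame. We may therefore say that a flag is up, down or forced *at $\phi$*.

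For a flag $e$, let $\theta(e)\in(0,\pi)$ be the angle through which its line must turn to become parallel to the line crossing at its head. The turn is clockwise if the cell is on the right, and counterclockwise otherwise. Define $\theta^-(e)$ in the same way using the line crossing at its tail. At $\phi$, the flag is up exactly if $\theta(e)<\phi$, and its previous edge is up exactly if $\theta^-(e)<\phi$.

No two lines are parallel, so $\theta^-\ne\theta$. The distribution of $(\theta^-,\theta)$ over all flags has two symmetries. Changing the cell gives $(\pi-\theta^-,\pi-\theta)$. Changing both the cell and the direction gives $(\theta,\theta^-)$.

By the second symmetry, the patterns (previous type, own type) at $\phi$ occur in the following proportions, up to $o(1)$, for some $\tau=\tau(\phi)$:

| up, up | up, down | down, up | down, down |
|---|---|---|---|
| $q-\tau$ | $\tau$ | $\tau$ | $1-q-\tau$ |

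Let $u(\phi)$ be the proportion of all flags that are forced at $\phi$ and have previous type up. Let $v(\phi)$ be the corresponding proportion with previous type down.

**Lemma 12.** *We have*
$$\text{(a)}\quad u+v\ge\frac{q-\tau}2-o(1),\qquad\qquad\text{(b)}\quad\frac1\pi\int_0^\pi u\,d\phi\ge\frac14-o(1).$$

*Proof.* (a) By the two symmetries, the flags $e'$ with
$$\pi-\phi<\theta^-(e')<\theta(e')$$
have proportion $(q-\tau)/2+o(1)$. Let $e$ be the directed edge that precedes $e'$ on the boundary of its cell. With $O(m)$ exceptions, $e$ is inner and so defines a flag with the same cell. The map $e'\mapsto e$ is injective, and $\theta(e)=\pi-\theta^-(e')$. Thus
$$\theta(e)<\phi\qquad\text{and}\qquad\theta(e)+\theta(e')>\pi.$$

Consider the frame in which $e$ is active with slope angle $\phi$. Here $e$ is an up-edge, so $e'$ follows it on the upper chain and has slope angle $\phi-\theta(e)$. This is less than $\theta(e')$, so $e'$ is a down-edge. At its head it meets the last edge of the lower chain, whose slope angle is
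$$\phi-\theta(e)-\theta(e')+\pi<\phi.$$
Hence $e$ is forced at $\phi$.

(b) The rerouted patch has $X+m+1$ cells, of which at most $2m$ touch $\partial S$. Consider one of the others. The first edge of its upper chain and the last edge of its lower chain have different slopes. Replacing $g$ by $-g$ preserves slopes and exchanges the roles of these two edges. So in one of the two frames, the first edge of the upper chain is forced. The previous edge on its pseudoline is an up-edge.

The expected number of forced inner edges with previous type up is therefore at least $X/2-O(m)$. It also equals $(2X-O(m))\frac1\pi\int_0^\pi u\,d\phi$. ∎

### 7.3 Choosing the parameters

The *cost* of a flag at $\phi$ is minus the logarithm of the probability that its type is guessed correctly. By the table of proportions, the mean cost at $\phi$ is
$$C(\phi)=(q-\tau-u)\ln\frac{\lambda+\mu}{\lambda}+\tau\ln\frac{\lambda+\mu}{\mu}+(\tau-v)\ln(1+\mu)+(1-q-\tau)\ln\frac{1+\mu}{\mu}.$$
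We suppress the $o(1)$ errors in the proportions. For the parameters chosen below all logarithms are $O(1+|\ln\phi|)$, so these errors remain $o(1)$ after integration. Thus
$$\mathbb E_g[-\ln p_g(A)]=2X\left(\frac1\pi\int_0^\pi C\,d\phi+o(1)\right).\tag{8}$$

Put $\beta=q\ln(\lambda+\mu)+(1-q)\ln(1+1/\mu)$. Rearranging, and then using Lemma 12(a) and $\lambda\le1$, we find
$$\begin{aligned}C&=\beta+(q-\tau)\ln\frac1\lambda-u\ln\frac{\lambda+\mu}\lambda-v\ln(1+\mu)\\&\le\beta-u\ln\bigl(\lambda(\lambda+\mu)\bigr)-v\ln\bigl(\lambda^2(1+\mu)\bigr).\end{aligned}$$
Suppose that, for all $\phi$,
$$\lambda(\lambda+\mu)\ge\tfrac65\qquad\text{and}\qquad\lambda^2(1+\mu)\ge1.\tag{9}$$
Then (6), (7), (8) and Lemma 12(b) give
$$c\ln2\le\frac1\pi\int_0^\pi\beta\,d\phi-\frac14\ln\frac65.\tag{10}$$

We use the following parameters.

| interval $I$ | $\lambda$ | $\mu$ | upper bound on $\frac1\pi\int_I\beta\,d\phi$ |
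|---|---|---|---|
| $(0,\pi/2]$ | $\sin(\phi/2)$ | $\cot^2(\phi/2)$ | $0.18173$ |
| $(\pi/2,5\pi/8]$ | $3/4$ | $17/20$ | $0.07426$ |
| $(5\pi/8,3\pi/4]$ | $9/10$ | $13/30$ | $0.06141$ |
| $(3\pi/4,\pi)$ | $1$ | $1/5$ | $0.06564$ |
| total | | | $0.38304$ |

In the last three rows, (9) is immediate. Their integrals follow from
$$\frac1\pi\int_a^bq\,d\phi=\frac{b-a+\sin a-\sin b}{2\pi},$$
which takes the values $0.074615$, $0.097000$ and $0.237540$, to six decimals.

In the first row, $q=\lambda^2$ and $\lambda^2(1+\mu)=1$. The function $\lambda(\lambda+\mu)=\lambda^2-\lambda+1/\lambda$ decreases on $(0,1/\sqrt2\,]$ to the value $\frac12+\frac1{\sqrt2}>\frac65$. So (9) holds. With $H(q)=-q\ln q-(1-q)\ln(1-q)$, we have
$$\beta=H(q)+\lambda^2\ln(1-\lambda^2+\lambda^3)\le H(q)-\lambda^4+\lambda^5.$$
The Fourier series $\ln q=-2\ln2-2\sum_{k\ge1}\cos(k\phi)/k$ shows that
$$\frac1\pi\int_0^{\pi/2}H(q)\,d\phi=-\frac1\pi\int_0^\pi q\ln q\,d\phi=\ln2-\frac12.$$
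Hence the first row contributes at most
$$\left(\ln2-\frac12\right)-\left(\frac3{16}-\frac1{2\pi}\right)+\frac2\pi\left(\frac8{15}-\frac{43}{60\sqrt2}\right)<0.18173.$$

Finally, $\frac14\ln\frac65>0.04558$, so (10) yields:

**Proposition 13.** $c<0.33746/\ln2<0.4869$.

Together with Theorem 2 and Proposition 9, this proves Theorem 1.

## 8 Discussion

We have not determined the value of $c$. The Monte Carlo estimate of $0.5676$ nats per tile in [5] suggests $c\approx0.409$.

By Theorem 2, a better lower bound needs only one periodic patch with a better ratio than $P_6$, and such patches approach $c$ arbitrarily closely. There is no need to treat several regions or to recurse within bundles. For example, the four-bundle patch of [2, Section 3.1] has $224$ crossing pairs and more than $2^{122.94}$ reroutings. By (4), it alone gives $c>0.2744$, which already exceeds the bound obtained there from twelve bundles and nineteen regions.

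For the upper bound, isotropy accounts for much of the gain. Taking $\lambda=1$ and $\mu=(1-q)/q$, and ignoring forced edges, already gives $c\le2-\log_2e<0.5574$. Our guessing rule uses the slope of the edge below only to recognize forced edges. Using its actual value should lower the bound further.

## A Proofs of Lemmas 3 and 4

*Proof of Lemma 3.* Each swap changes $\operatorname{cr}$ by one, which proves the second inequality.

Realize the $t\le\varepsilon m^2$ swaps by a fixed annulus with $t$ crossings. Attach it around a rerouting $A$ of $P$, and call the resulting system of curves $\hat A$. Removing these crossings from the outside in recovers $A$ from $\hat A$.

We turn $\hat A$ into a rerouting $A'$ of $P'$ by treating the new crossings one at a time, from the inside out. If the two segments involved have not crossed before, do nothing. Otherwise they now bound a lens. Smooth its two corners, so that the segments exchange the sides of the lens and become disjoint. Any other segment crosses the boundary of the lens an even number of times, and each side at most once. So it crosses both sides or neither, and it keeps its number of crossings with each of the two segments. In total we smooth at most $2t$ crossings.

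To recover $\hat A$ from $A'$, mark each smoothing by a short arc joining the two strands. These arcs are pairwise disjoint, and each lies in one cell of $A'$. Their at most $4t$ ends can be distributed over the at most $m^2$ edges of $A'$ in at most $\binom{m^2+4t}{4t}$ ways. One bit per end specifies the side of the edge. A second bit per end, an opening or closing parenthesis, specifies the noncrossing matching in each cell. Therefore
$$F(P)\le\binom{m^2+4t}{4t}2^{8t}F(P').$$
The same holds with $P$ and $P'$ exchanged. We may thus take
$$\omega(\varepsilon)=4\varepsilon\log_2\left(e+\frac e{4\varepsilon}\right)+8\varepsilon.\qquad∎$$

*Proof of Lemma 4.* Cut the boundary into at most $k$ arcs, each containing at most $4Cr/k+2$ endpoints of $P$ and $P'$ together. Let $[x,x']$ and $[y,y']$ be two of these arcs, with $x,x',y,y'$ in cyclic order. The number of segments of $P$ joining them is
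$$\tfrac12\bigl(d_P(x,y)+d_P(x',y')-d_P(x,y')-d_P(x',y)\bigr).$$
It differs by at most $2\delta r$ from the corresponding number for $P'$. By declaring at most $k^2\delta r$ segments *surplus*, we can make the remaining numbers equal for all pairs of distinct arcs.

Call a segment *trivial* if its endpoints are consecutive. Trivial segments affect neither $f$ nor $\operatorname{cr}$. In each patch, permute the endpoints within the arcs so that all segments with both ends in one arc become trivial, and so that the other non-surplus segments have the same bipermutation in both patches. Then make each surplus segment trivial by moving one of its ends next to the other. Each patch needs at most
$$k\left(\frac{4Cr}k+2\right)^2+2Ck^2\delta r^2$$
swaps, after which the two agree up to trivial segments.

Choose first $k$ large and then $\delta$ small. For $r\ge1/\delta$, the number of swaps is then an arbitrarily small multiple of $r^2$. Lemma 3 completes the proof. ∎
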